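\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\chr}{char}

\title{NOETHER'S PROBLEM AND THE ABELIANIZATION OF A FINITE GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a field $k$ and a finite group $G$, let $k(G)$ be the fixed field of the regular representation of $G$ over $k$. Theorem. If $k(G)$ is stably rational over $k$, then $k(G/[G,G])$ is rational over $k$. Thus the ideal class obstruction found by Swan and Lenstra for abelian groups applies to every finite group over every field. We deduce that, over a fixed number field, Noether's problem has a negative answer for almost all groups of almost all orders, and for \emph{all} groups of almost all odd orders. Over $\Q$ the answer is negative for all the groups $GL_n(\F_q)$ unless $q$ lies in an explicit sparse set, and for all groups of order $p^n$ once $p$ is large in terms of $n$.
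\end{abstract}

\section{Introduction}

Let $k$ be a field. A finite subgroup $G$ of $GL_n(k)$ acts on $k(x_1,\ldots,x_n)$ by linear substitutions, and the rationality problem asks whether the fixed field $k(x_1,\ldots,x_n)^G$ is rational over $k$. The fixed field of the regular representation is denoted by $k(G)$; in this case the question is Noether's problem. The fixed fields of any two faithful representations of $G$ are stably isomorphic. Hence, if $k(G)$ is not stably rational, no faithful representation of $G$ has a rational fixed field.

Kitayama and Yamasaki \cite{KY} and Kang and Zhou \cite{KZ} solved the problem for the subgroups of $GL_4(\Q)$. The answer is negative for just two conjugacy classes, which consist of groups isomorphic to $C_8$ and to $C_3\rtimes C_8$. In both cases the abelianization $G^{\ab}=G/[G,G]$ is $C_8$, and $\Q(C_8)$ is not rational. Our purpose is to show that a negative answer for $G^{\ab}$ forces a negative answer for $G$, in every dimension and over every field.

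Swan \cite{Sw} proved that $\Q(C_{47})$ is not rational by exhibiting a non-principal ideal of $\Z[\zeta_{46}]$. After further work of Voskresenskii and of Endo and Miyata \cite{EM}, Lenstra \cite{Le} settled the problem for all abelian groups (see Theorem \ref{t2.2}). The two earlier results closest to ours are the following.

\begin{theorem}[Plans {\cite[Corollary 1.2]{Pl}}]\label{t1.1}
Let $\mathcal N$ be the set of positive integers which divide
\[
2^2\cdot 3^j\cdot 5^2\cdot 7^2\cdot 11\cdot 13\cdot 17\cdot 19\cdot 23\cdot 29\cdot 31\cdot 37\cdot 41\cdot 43\cdot 61\cdot 67\cdot 71
\]
for some $j\ge 0$. Then $\Q(C_m)$ is rational over $\Q$ if and only if $m\in\mathcal N$.
\end{theorem}

\begin{theorem}[Sonn \cite{So} for $k=\Q$; Hoshi, Kang and Yamasaki \cite{HKY}]\label{t1.2}
Suppose that $\chr k=0$ and that $k(\zeta_{2^r})/k$ is not cyclic. If $C_{2^r}$ is a quotient of $G$, then $k(G)$ is not stably rational over $k$.
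\end{theorem}

The obstruction in Theorem \ref{t1.2} is an obstruction to retract rationality. Swan's obstruction is of a different nature, since $\Q(C_{47})$ is retract rational. It is not inherited from quotients, or even from direct factors: $\Q(C_{47}^3)$ is rational, because $\Q(\zeta_{46})$ has class number $3$. As far as we know, it has been available only for groups whose fixed field can be reduced to that of an abelian group. Our main result says that it is always inherited from the \emph{largest} abelian quotient.

\begin{theorem}\label{t1.3}
Let $k$ be any field, and let $G$ and $H$ be any finite groups.

{\rm (1)} If $k(G)$ is stably rational over $k$, then $k(G^{\ab})$ is rational over $k$.

{\rm (2)} If $k(G)$ and $k(H)$ are stably isomorphic over $k$, then so are $k(G^{\ab})$ and $k(H^{\ab})$.

{\rm (3)} If $k$ is infinite and $k(G)$ is retract rational over $k$, then so is $k(G^{\ab})$.
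\end{theorem}

No splitting of $G\to G^{\ab}$ is assumed, and nothing need be known about $[G,G]$. Part (1) and Lenstra's theorem contain Theorem \ref{t1.2}. Together with Theorem \ref{t1.1}, they give the following explicit statements.

\begin{theorem}\label{t1.4}
{\rm (1)} If $G^{\ab}$ is cyclic and its order is not in $\mathcal N$, then $\Q(G)$ is not stably rational over $\Q$.

{\rm (2)} If $q-1\notin\mathcal N$, then $\Q(GL_n(\F_q))$ is not stably rational over $\Q$ for any $n\ge1$. This covers all but $O(\log x)$ of the prime powers $q\le x$.

{\rm (3)} Let $n\ge 2$, and let the wreath product $C_m\wr S_n$ permute $mn$ variables in the natural way. The fixed field is rational over $\Q$ if and only if $m\in\mathcal N$.
\end{theorem}

Now let $k$ be a number field. Call an odd prime $p$ \emph{exceptional} if $[k(\zeta_p):k]\le2$, and call $2$ exceptional if $k(\zeta_{2^r})/k$ is cyclic for all $r$. There are finitely many exceptional primes; for $k=\Q$ the only one is $3$. Away from these primes, a group with few generators and a positive answer to Noether's problem must be close to perfect.

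\begin{theorem}\label{t1.5}
Let $k$ be a number field, and suppose that $k(G)$ is stably rational over $k$.

{\rm (1)} Let $p\ge5$ be a prime which is unramified in $k$ and divides $|G^{\ab}|$, and let $d_p$ be the $p$-rank of $G^{\ab}$. Then
\[
\varphi(p-1)\le \frac{12}{\log 5}\,d_p\log p.
\]

{\rm (2)} Suppose that $G^{\ab}$ is generated by $d\ge1$ elements. If $p$ is not exceptional and $p^s$ divides the exponent of $G^{\ab}$, then $p^s\le c\,d\log^2(2d)$, where $c$ depends only on $k$. In particular, the part of $|G^{\ab}|$ prime to the exceptional primes is bounded in terms of $k$ and $d$.
\end{theorem}

Thus, for fixed $n\ge 1$ and all large $p$, no group of order $p^n$ has a stably rational fixed field over $k$. For instance, the answer over $\Q$ is negative for both non-abelian groups of order $167^3$. Our last result treats groups of a typical order.

\begin{theorem}\label{t1.6}
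Let $k$ be a number field. Let $g(n)$ be the number of isomorphism classes of groups of order $n$, and let $g_k(n)$ be the number of those for which $k(G)$ is stably rational over $k$.

{\rm (1)} The set of odd integers $n$ with $g_k(n)>0$ has density zero.

{\rm (2)} For every $\varepsilon>0$, the set of all integers $n$ with $g_k(n)>\varepsilon g(n)$ has density zero.
\end{theorem}

Theorem \ref{t1.6} cannot be obtained from the unramified Brauer group, or from any other obstruction to retract rationality. Indeed, a group of odd square-free order is a semi-direct product of two cyclic groups of coprime orders. It has a generic Galois extension over $k$ by Saltman \cite{Sa1}, so its fixed field is retract rational \cite{Sa2}.

The method gives no information when $k(G^{\ab})$ is rational. In particular it says nothing about perfect groups or algebraically closed fields, and we do not decide Noether's problem over $\Q$ for the dihedral group of order $94$.

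The proof of Theorem \ref{t1.3} is short, and it does not compute the fixed field. We invert one invariant polynomial which is divisible by semi-invariants of all weights. Over the separable closure of $k$ the resulting ring of invariants is factorial, and its group of units is governed by the linear characters of $G$ alone. Swan's comparison of unit groups \cite{Sw} can then be applied. The link between characters and divisor classes of rings of invariants is classical (see Nakajima \cite{Na}). For homogeneous spaces with \emph{connected} stabilizer, Colliot-Th\'el\`ene and Kunyavskii \cite{CTK} related the Picard lattice of a compactification to the characters of the stabilizer. The height argument in Section 5 is that of Amoroso and Dvornicich \cite{AD}, which Plans \cite{Pl} applied to cyclic groups over $\Q$.

Section 2 collects the results that we quote. Section 3 puts Swan's argument in the form we need, and Theorem \ref{t1.3} is proved in Section 4. Theorems \ref{t1.4} and \ref{t1.5} are proved in Section 5, and Theorem \ref{t1.6} in Section 6.

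Notation and terminology. We write $C_n$ for a cyclic group of order $n$, $\zeta_n$ for a primitive $n$-th root of unity, and $\varphi$ for Euler's function. Density means natural density. Two extensions $K$, $K'$ of $k$ are \emph{stably isomorphic} if $K(t_1,\ldots,t_a)\simeq K'(t_1,\ldots,t_b)$ over $k$ for some $a$, $b$. The field $K$ is \emph{stably rational} if it is stably isomorphic to $k$. For infinite $k$, the field $K$ is \emph{retract rational} if it is the quotient field of a finitely generated $k$-algebra $R$ whose identity map factors through a $k$-algebra $k[t_1,\ldots,t_a][1/h]$.

\section{Preliminaries}

The following known results will be used.

\begin{theorem}[Hajja and Kang {\cite[Theorem 1]{HK}}]\label{t2.1}
Let a finite group $G$ act on a rational function field $L(x_1,\ldots,x_n)$. Assume that $G$ preserves both $L$ and $\sum_i Lx_i$, and that it acts faithfully on $L$. Then $L(x_1,\ldots,x_n)^G$ is rational over $L^G$.
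\end{theorem}

Applied to a direct sum of two faithful representations, this shows that their fixed fields are stably isomorphic.

To state Lenstra's theorem, let $A$ be a finite abelian group, written additively, and put $m(p,s)=\dim_{\F_p}p^{s-1}A/p^sA$. Let $K/k$ be a cyclic extension of degree $n$ contained in a cyclotomic extension of $k$, and fix a generator $\tau$ of $\Gal(K/k)$. For an odd prime $p\ne\chr k$ with $\zeta_p\in K$, choose $t_p\in\Z$ with $\tau(\zeta_p)=\zeta_p^{t_p}$. In the ring of cyclotomic integers $\Z[\zeta_n]$, define the ideal
\begin{equation}\label{2-1}
\fa_K(A)=\prod_{(p,s)}(p,\ \zeta_n-t_p)^{m(p,s)}.
\end{equation}
Here $(p,s)$ runs over the pairs such that $p\neq\chr k$ is an odd prime, $s\ge1$, and $k(\zeta_{p^s})=K$.

\begin{theorem}[Lenstra \cite{Le}]\label{t2.2}
Let $2^r$ be the highest power of $2$ dividing the exponent of $A$. The following are equivalent.
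\begin{enumerate}
\item[{\rm (i)}] $k(A)$ is rational over $k$.
\item[{\rm (ii)}] $k(A)$ is stably rational over $k$.
\item[{\rm (iii)}] All the ideals $\fa_K(A)$ are principal and, if $\chr k\ne2$, the extension $k(\zeta_{2^r})/k$ is cyclic.
\end{enumerate}
\end{theorem}

\begin{theorem}[Kuniyoshi \cite{Ku}]\label{t2.3}
If $\chr k=p>0$ and $A$ is a finite abelian $p$-group, then $k(A)$ is rational over $k$.
\end{theorem}

\begin{theorem}[Saltman {\cite[Proposition 3.6]{Sa2}}]\label{t2.4}
Over an infinite field, an extension which is stably isomorphic to a retract rational extension is retract rational.
\end{theorem}

\begin{theorem}[Amoroso and Dvornicich \cite{AD}]\label{t2.5}
Let $\beta$ be a non-zero element of an abelian extension of $\Q$. If $\beta$ is not a root of unity, its absolute logarithmic Weil height satisfies $h(\beta)\ge(\log5)/12$.
\end{theorem}

\begin{theorem}[Brun--Titchmarsh inequality \cite{MV}]\label{t2.6}
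If $\gcd(a,q)=1$ and $x>q$, there are at most $2x/(\varphi(q)\log(x/q))$ primes $p\le x$ with $p\equiv a\pmod q$.
\end{theorem}

\section{The units of a factorial model}

The material of this section goes back to Swan \cite{Sw}; see also \cite{EM,Le}. We give the proofs, which are valid in every characteristic.

Let $k_s$ be a separable closure of $k$ and $\Gamma=\Gal(k_s/k)$. A \emph{$\Gamma$-lattice} is a free abelian group of finite rank with a continuous action of $\Gamma$. It is a \emph{permutation lattice} if it has a basis permuted by $\Gamma$. For a $\Gamma$-lattice $M$, let $k_s(M)$ be the quotient field of the group algebra $k_s[M]$, with $\Gamma$ acting on both $k_s$ and $M$. Put
\[
F(M)=k_s(M)^\Gamma .
\]

\begin{lemma}\label{l3.1}
Let $0\to M\to E\to P\to0$ be an exact sequence of $\Gamma$-lattices, where $P$ is a permutation lattice. Then $F(E)$ is rational over $F(M)$.
\end{lemma}

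\begin{proof}
Choose a finite Galois extension $L/k$ such that $\Gamma$ acts on $E$ through $\pi=\Gal(L/k)$. Then $F(E)=L(E)^\pi$ and $F(M)=L(M)^\pi$. Lift a permuted basis of $P$ to monomials $y_1,\ldots,y_a\in L[E]$. They are algebraically independent generators of $L(E)$ over $L(M)$. Each element of $\pi$ sends $y_i$ to some $y_j$ times an element of $L(M)^\times$. Now apply Theorem \ref{t2.1}.
\end{proof}

\begin{defn}\label{d3.2}
For a $k$-algebra $R$, write $\bar R=R\otimes_kk_s$ and $U(R)=\bar R^\times/k_s^\times$. A \emph{factorial model} of a field $K\supset k$ is a finitely generated $k$-algebra $R$ with quotient field $K$, such that $\bar R$ is a unique factorization domain and $U(R)$ is a $\Gamma$-lattice.
\end{defn}

Let $R$ be a factorial model of $K$. Then $R[t]$ is a factorial model of $K(t)$, and $U(R[t])=U(R)$. If $0\ne r\in R$, then $R[1/r]$ is a factorial model of $K$, and unique factorization gives an exact sequence
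\begin{equation}\label{3-1}
0\to U(R)\to U(R[1/r])\to P\to0.
\end{equation}
Here $P$ is the permutation lattice on the height one primes of $\bar R$ containing $r$.

\begin{lemma}\label{l3.3}
If two finitely generated $k$-algebras $R$, $R'$ have the same quotient field, then $R[1/r]=R'[1/r']$ for some non-zero $r\in R$ and $r'\in R'$.
\end{lemma}

\begin{proof}
Choose $0\neq a\in R'$ with $R\subset R'[1/a]$, and then $0\ne r\in R$ with $R'[1/a]\subset R[1/r]$. Write $r=b/a^j$ with $b\in R'$. Then $R[1/r]=R'[1/(ab)]$.
\end{proof}

\begin{lemma}\label{l3.4}
Let $R$ and $R'$ be factorial models of $K$ and $K'$ respectively.

{\rm (1)} If $K$ and $K'$ are stably isomorphic, then so are $F(U(R))$ and $F(U(R'))$.

{\rm (2)} If $k$ is infinite and $K$ is retract rational, then so is $F(U(R))$.
\end{lemma}

\begin{proof}
(1) After adjoining variables to $R$ and $R'$ we may assume that $K=K'$. Let $R''$ be a common localization as in Lemma \ref{l3.3}. By \eqref{3-1} and Lemma \ref{l3.1}, the field $F(U(R''))$ is rational over both $F(U(R))$ and $F(U(R'))$.

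(2) Let $R_0$ be a finitely generated $k$-algebra with quotient field $K$, and let $i:R_0\to S_0$ and $j:S_0\to R_0$ satisfy $ji=\mathrm{id}$, where $S_0=k[t_1,\ldots,t_a][1/h]$. By Lemma \ref{l3.3} there is a common localization $R_1=R_0[1/r_0]=R[1/r]$. The maps $i$ and $j$ extend, and they make $R_1$ a retract of $S_1=S_0[1/i(r_0)]$. Hence $M=U(R_1)$ is a direct summand of $P=U(S_1)$. The lattice $P$ is a permutation lattice, by \eqref{3-1} applied to the polynomial ring.

It follows that $k_s[M]^\Gamma$ is a retract of $k_s[P]^\Gamma$. The latter is the coordinate ring of the multiplicative group of an \'etale $k$-algebra, that is, a polynomial ring with the norm form inverted. So $F(M)$ is retract rational. It is rational over $F(U(R))$ by \eqref{3-1} and Lemma \ref{l3.1}, and Theorem \ref{t2.4} finishes the proof.
\end{proof}

\section{The passage from $G$ to $G^{\ab}$}

In this section $k$ is an arbitrary field. Theorem \ref{t1.3} will follow from the next result.

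\begin{theorem}\label{t4.1}
Let $G$ be a finite subgroup of $GL_n(k)$. Then $k(x_1,\ldots,x_n)^G$ has a factorial model $R$ such that $F(U(R))$ is stably isomorphic to $k(G^{\ab})$.
\end{theorem}

\begin{proof}
Put $B=k_s[x_1,\ldots,x_n]$ and $X=\Hom(G,k_s^\times)$. The actions of $G$ and $\Gamma$ on $B$ commute, and $X$ is a finite $\Gamma$-module by $\gamma\cdot\chi=\gamma\circ\chi$. We say that a non-zero $b\in k_s(x_1,\ldots,x_n)$ has \emph{weight} $\chi\in X$ if $\sigma(b)=\chi(\sigma)b$ for all $\sigma\in G$.

\medskip
Step 1. We construct $R$. For $\chi\in X$, the operator $\sum_{\sigma\in G}\chi(\sigma)^{-1}\sigma$ is non-zero on $B$, by Dedekind's lemma on the linear independence of characters. Any non-zero element $b_\chi$ of its image has weight $\chi$. Let $f$ be the product of the finitely many distinct images of $\prod_{\chi\in X}b_\chi$ under $G\times\Gamma$. Then $f$ is a non-zero element of $k[x_1,\ldots,x_n]^G$, and every $b_\chi$ divides $f$ in $B$. Define
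\[
R=k[x_1,\ldots,x_n][1/f]^G.
\]
By Noether's finiteness theorem $R$ is a finitely generated $k$-algebra. Its quotient field is $k(x_1,\ldots,x_n)^G$, and $\bar R=B[1/f]^G$.

\medskip
Step 2. We compute $U(R)$. For each $G$-orbit $\omega$ of height one primes of $B$, choose a generator $q_\omega$ of the product of the primes in $\omega$. Since $B^\times=k_s^\times$, the polynomial $q_\omega$ has a weight $\chi_\omega\in X$, which does not depend on the choice. The group $\Gamma$ permutes the orbits, and $\chi_{\gamma\omega}=\gamma\cdot\chi_\omega$.

A rational function which has a weight has a $G$-stable divisor. It can therefore be written uniquely as
\begin{equation}\label{4-1}
c\prod_\omega q_\omega^{e_\omega},\qquad c\in k_s^\times,\quad e_\omega\in\Z,
\end{equation}
with almost all $e_\omega$ zero, and its weight is $\prod_\omega\chi_\omega^{e_\omega}$.

Let $\Omega$ be the finite $\Gamma$-set of those $\omega$ for which $q_\omega$ divides $f$. The $\Gamma$-homomorphism $\Z[\Omega]\to X$, $\omega\mapsto\chi_\omega$, is surjective, because the expression \eqref{4-1} for $b_\chi$ involves only orbits in $\Omega$. The units of $\bar R$ are the elements \eqref{4-1} of trivial weight with $e_\omega=0$ for all $\omega\notin\Omega$. Thus we have an exact sequence of $\Gamma$-modules
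\begin{equation}\label{4-2}
0\to U(R)\to\Z[\Omega]\to X\to0.
\end{equation}
In particular $U(R)$ is a $\Gamma$-lattice.

\medskip
Step 3. We show that $\bar R$ is factorial. Let $\omega\notin\Omega$. By the surjectivity in \eqref{4-2}, there is a unit $u_\omega$ of $B[1/f]$ of weight $\chi_\omega^{-1}$. Put $q'_\omega=u_\omega q_\omega\in\bar R$. By \eqref{4-1}, each non-zero element of $\bar R$ is uniquely of the form
\[
u\prod_{\omega\notin\Omega}(q'_\omega)^{e_\omega},\qquad u\in B[1/f]^\times,\quad e_\omega\ge0 .
\]
The factor $u$ is necessarily $G$-invariant, so it is a unit of $\bar R$. Hence $(\bar R\setminus\{0\})/\bar R^\times$ is the free commutative monoid on the $q'_\omega$. This says that $\bar R$ is a unique factorization domain, and so $R$ is a factorial model.

\medskip
Step 4. We describe $k(G^{\ab})$. Write $G^{\ab}=A_0\times A$, where $A_0$ is the Sylow $p$-subgroup if $\chr k=p>0$, and $A_0=1$ if $\chr k=0$. Then $X=\Hom(A,k_s^\times)$ and $|X|=|A|$.

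The direct sum of the regular representations of $A_0$ and $A$ is a faithful representation of $G^{\ab}$. Its fixed field is the free composite of $k(A_0)$ and $k(A)$, which is rational over $k(A)$ by Theorem \ref{t2.3}. So $k(G^{\ab})$ is stably isomorphic to $k(A)$.

Let $z_a$ $(a\in A)$ be the variables of the regular representation of $A$, and put $y_\chi=\sum_{a\in A}\chi(a)^{-1}z_a$ for $\chi\in X$. The $y_\chi$ form a basis of $\sum_a k_sz_a$, with $a(y_\chi)=\chi(a)y_\chi$ and $\gamma(y_\chi)=y_{\gamma\cdot\chi}$. The field $k_s(y_\chi:\chi\in X)^A$ is generated over $k_s$ by the invariant Laurent monomials in the $y_\chi$. Therefore $k(A)=F(M)$, where $M$ is defined by the exact sequence
\begin{equation}\label{4-3}
0\to M\to\Z[X]\to X\to0
\end{equation}
and $\Z[X]$ is the permutation lattice on the set $X$.

\medskip
Step 5. Let $E\subset\Z[\Omega]\oplus\Z[X]$ be the fibre product of the two surjections onto $X$ in \eqref{4-2} and \eqref{4-3}. The two projections give exact sequences of $\Gamma$-lattices
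\[
0\to U(R)\to E\to\Z[X]\to0,\qquad 0\to M\to E\to\Z[\Omega]\to0.
\]
By Lemma \ref{l3.1}, $F(E)$ is rational over both $F(U(R))$ and $F(M)=k(A)$. By Step 4, $F(U(R))$ is stably isomorphic to $k(G^{\ab})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Apply Theorem \ref{t4.1} to the regular representations of $G$ and $H$. Part (2) follows from Lemma \ref{l3.4}(1). Part (3) follows from Lemma \ref{l3.4}(2) and Theorem \ref{t2.4}. For part (1), take $H=1$ in (2). This shows that $k(G^{\ab})$ is stably rational, and hence it is rational by Theorem \ref{t2.2}.
\end{proof}

\section{The abelianization over a number field}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Part (1) is Theorem \ref{t1.3}(1) combined with Theorem \ref{t1.1}. Part (2) follows from (1), since $GL_n(\F_q)^{\ab}\simeq C_{q-1}$ for $q>2$, and $\mathcal N$ has $O(\log x)$ elements up to $x$.

For (3), note that $(C_m\wr S_n)^{\ab}\simeq C_m\times C_2$. Condition (iii) of Theorem \ref{t2.2} is the same for $C_m\times C_2$ as for $C_m$. So, if the fixed field is rational, then $m\in\mathcal N$ by Theorems \ref{t1.3} and \ref{t1.1}.

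Conversely, let $m\in\mathcal N$, and denote the variables by $x_{ij}$ $(1\le i\le m,\ 1\le j\le n)$. Choose $m$ generators of $\Q(C_m)$, and let $y_{1j},\ldots,y_{mj}$ be these rational functions evaluated at $x_{1j},\ldots,x_{mj}$. The fixed field of $C_m^n$ is generated by the $y_{ij}$, and $S_n$ permutes the second index. By Theorem \ref{t2.1}, the fixed field of $C_m\wr S_n$ is rational over $\Q(y_{11},\ldots,y_{1n})^{S_n}$, which is rational over $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}]
Put $A=G^{\ab}$ and $D=[k:\Q]$. By Theorem \ref{t1.3}, the group $A$ satisfies condition (iii) of Theorem \ref{t2.2}.

\medskip
Step 1. Let $p$ be an odd prime which is not exceptional, and suppose that $p^s$ divides the exponent of $A$, where $s\ge1$. Put $K=k(\zeta_{p^s})$, $n=[K:k]$ and $\fa=\fa_K(A)$. We claim that
\begin{equation}\label{5-1}
\varphi(n)\le\frac{12}{\log5}\log N(\fa),
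\end{equation}
where $N$ denotes the absolute norm.

We have $n=n_0p^j$, where $n_0=[k(\zeta_p):k]$ is the order of $t_p$ modulo $p$. Hence $t_p$ is a root modulo $p$ of the $n$-th cyclotomic polynomial, and $\fp=(p,\zeta_n-t_p)$ is a prime ideal of norm $p$. The same argument applies to the other factors in \eqref{2-1}. The complex conjugate $\bar\fp$ equals $\fp$ only if $t_p^2\equiv1\pmod p$. Since $n_0\ge3$, we get $\bar\fp\ne\fp$.

By \eqref{2-1}, $\fp$ divides $\fa$, and no other prime above $p$ does. Let $\alpha$ generate $\fa$, and put $\beta=\alpha/\bar\alpha$. Then $\beta$ has positive valuation at $\fp$, so it is not a root of unity. All conjugates of $\beta$ have absolute value $1$, and the denominator ideal of $\beta$ divides $\bar\fa$. Hence $h(\beta)\le\log N(\fa)/\varphi(n)$. Now \eqref{5-1} follows from Theorem \ref{t2.5}.

\medskip
Step 2. We prove (1). Since $p$ is unramified in $k$, we have $[k(\zeta_{p^s}):k]=\varphi(p^s)$ for all $s$. In particular $p$ is not exceptional. Take $K=k(\zeta_p)$, so that $n=p-1$. The prime $p$ ramifies in $K$, but it does not ramify in $k(\zeta_{l^s})$ for any prime $l\ne p$. So $(p,1)$ is the only pair occurring in \eqref{2-1}, and $N(\fa)=p^{d_p}$. The assertion is now \eqref{5-1}.

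\medskip
Step 3. We prove (2). If $2$ is not exceptional, then $k(\zeta_{2^r})/k$ is non-cyclic for all large $r$. Hence condition (iii) bounds the power of $2$ in the exponent of $A$ in terms of $k$.

For odd $p$ we use the notation of Step 1. Let $w$ be the number of roots of unity in $K$. If a pair $(l,s')$ occurs in \eqref{2-1}, then $l^{s'}$ divides $w$ and $m(l,s')\le d$. Hence $N(\fa)\le w^d$. Moreover $\varphi(w)\le nD$, so that $w\le2\varphi(w)^2\le2n^2D^2$. Using the elementary inequality $\varphi(n)\ge n/\log_2(2n)$, we deduce from \eqref{5-1} that
\[
n\le c_1d\log^2(2n),\qquad\text{and therefore}\qquad n\le c_2d\log^2(2d),
\]
where $c_1$ and $c_2$ depend only on $D$. Since $p^s\le2\varphi(p^s)\le2nD$, the bound for $p^s$ follows. The last assertion holds because $|A|$ divides the $d$-th power of the exponent of $A$.
\end{proof}

\begin{remark}
Neither restriction in Theorem \ref{t1.5}(2) can be dropped. If $p$ is exceptional, then $k(A)$ is rational for every abelian $p$-group $A$ by Theorem \ref{t2.2}. Indeed, for odd $p$ the ring $\Z[\zeta_n]$ is then $\Z$ or $\Z[\zeta_{p^j}]$, and its prime above $p$ is principal. Also, for any odd prime $p$, the field $k(C_p^d)$ is rational when $d$ is the class number of $\Q(\zeta_n)$, where $n=[k(\zeta_p):k]$.
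\end{remark}

\section{The groups of almost all orders}

Call an odd prime $p$ \emph{good} for a positive integer $n$ if $p$ divides $n$ exactly once and $\gcd(p-1,n)\le2$.

\begin{lemma}\label{l6.1}
For any $y>0$ and $\delta>0$ there is a finite set $S$ of primes larger than $y$, such that the integers having no good prime in $S$ form a set of density at most $\delta$.
\end{lemma}

\begin{proof}
Step 1. Choose an integer $z\ge\max(3,24/\delta)$, and let $Q$ be $4$ times the product of the odd primes up to $z$. For a prime $p\equiv-1\pmod Q$, let $\sigma(p)$ be the sum of $1/r$ over the odd primes $r$ dividing $p-1$. All these $r$ exceed $z$, and $p-1\equiv2\pmod4$.

Let $x$ be large. For a prime $r$ with $z<r\le\sqrt x$, Theorem \ref{t2.6} shows that at most $5x/((r-1)\varphi(Q)\log x)$ primes $p\le x$ satisfy both $p\equiv-1\pmod Q$ and $p\equiv1\pmod r$. Also $p-1$ has at most one prime factor larger than $\sqrt x$. Since $\sum_{r>z}1/(r(r-1))\le1/z$, we get
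\[
\sum_{\substack{p\le x\\ p\equiv-1\ (\mathrm{mod}\ Q)}}\sigma(p)\ \le\ \frac5z\cdot\frac{x}{\varphi(Q)\log x}+\sqrt x.
\]
By the prime number theorem for arithmetic progressions, the mean of $\sigma(p)$ over these primes is at most $6/z$ for large $x$. So at least half of them satisfy $\sigma(p)\le12/z\le\delta/2$. Consequently the sum of the reciprocals of the primes $p\equiv-1\pmod Q$ with $\sigma(p)\le\delta/2$ diverges. Choose a finite set $S$ of such primes, all larger than $y$, with
\begin{equation}\label{6-1}
\prod_{p\in S}\Bigl(1-\frac{p-1}{p^2}\Bigr)\le\frac\delta2.
\end{equation}

\medskip
Step 2. All the conditions on $n$ below are congruence conditions, and conditions at different primes are independent. The left side of \eqref{6-1} is the density of the integers which no prime of $S$ divides exactly once. The remaining integers are partitioned into sets $E_p$ $(p\in S)$, where $n\in E_p$ if $p$ is the largest prime of $S$ dividing $n$ exactly once.

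If $n\in E_p$, then $p$ is good for $n$ unless $n$ is divisible by an odd prime factor $r$ of $p-1$. Such an $r$ is smaller than $p$, whereas membership in $E_p$ involves only primes $\ge p$. So the proportion of $E_p$ for which $p$ is not good is at most $\sigma(p)\le\delta/2$. Summing over $p$ and adding \eqref{6-1} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.6}]
Since $\varphi(p-1)/\log p\to\infty$, Theorem \ref{t1.5}(1) provides a number $p_0$, depending only on $k$, with the following property:
\begin{equation}\label{6-2}
\begin{minipage}{0.82\textwidth}
if $k(G)$ is stably rational and a prime $p>p_0$ divides $|G|$ exactly once, then $p$ does not divide $|G^{\ab}|$.
\end{minipage}
\end{equation}

Step 1. We prove (1). Let $n$ be odd with a good prime $p>p_0$, so that $\gcd(p-1,n)=1$. Let $G$ have order $n$, and let $P$ be a Sylow $p$-subgroup. The order of $N_G(P)/C_G(P)$ divides both $p-1$ and $n$, so $P$ is central in its normalizer. By Burnside's normal complement theorem $C_p$ is a quotient of $G$. Hence $g_k(n)=0$ by \eqref{6-2}. By Lemma \ref{l6.1}, the integers having no good prime larger than $p_0$ form a set of density zero.

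\medskip
Step 2. For (2), fix $\varepsilon>0$ and $\delta>0$. Let $T$ be the set of orders of the finite characteristically simple groups which are not cyclic. Each element of $T$ is a perfect power or the order of a non-abelian simple group. By the classification of the finite simple groups and the formulae for their orders, $\sum_{m\in T}1/m$ converges. So there is an integer $b\ge2$ such that, outside a set of upper density at most $\delta$, every $n$ has the following property:
\begin{equation}\label{6-3}
\text{each element of $T$ which divides $n$ is at most $b$.}
\end{equation}
For such $n$, the highest power of $2$ dividing $n$ is also at most $b$.

Choose $t\ge 1$ with $b!\,(1-1/b)^t\le\varepsilon$. Apply Lemma \ref{l6.1} $t$ times, with $\delta/t$ in place of $\delta$ and with increasing values of $y$, to get $t$ disjoint sets of primes larger than $\max(p_0,b)$. Outside a set of upper density at most $2\delta$, every $n$ then satisfies \eqref{6-3} and has distinct good primes $p_1,\ldots,p_t>\max(p_0,b)$. As $\delta$ is arbitrary, it suffices to prove $g_k(n)\le\varepsilon g(n)$ for such an $n$.

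\medskip
Step 3. Let $G$ have order $n$, and suppose that $k(G)$ is stably rational. Let $P_i$ be a Sylow $p_i$-subgroup. By \eqref{6-2} we have $P_i\subset[G,G]$, so $P_i$ acts trivially on each chief factor of $G$ of prime order. Any other chief factor has order at most $b<p_i$ by \eqref{6-3}, so $P_i$ acts trivially on it as well. The intersection of the centralizers of all chief factors is the Fitting subgroup. Thus $P_i$ is a Sylow subgroup of the Fitting subgroup, and so it is normal in $G$.

By the Schur--Zassenhaus theorem, $G=(P_1\times\cdots\times P_t)\rtimes H$, where $H$ has order $n'=n/(p_1\cdots p_t)$. Since $\gcd(p_i-1,n)\le2$, the group $H$ acts on $P_i$ through a character $\chi_i\in Y(H)=\Hom(H,\{\pm1\})$. Every $\chi_i$ is non-trivial, by \eqref{6-2}.

\medskip
Step 4. For any group $H$ of order $n'$ and any $\chi\in Y(H)^t$, let $G(H,\chi)$ be the corresponding semi-direct product $(C_{p_1}\times\cdots\times C_{p_t})\rtimes H$, which has order $n$. Put $e_H=|Y(H)|$. It is a power of $2$ dividing $n$, so $e_H\le b$. By Step 3,
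\[
g_k(n)\le\sum_H(e_H-1)^t\le(1-1/b)^t\sum_He_H^t,
\]
where $H$ runs over the isomorphism classes of groups of order $n'$.

On the other hand, each $C_{p_i}$ is characteristic in $G(H,\chi)$. So an isomorphism $G(H,\chi)\simeq G(H',\chi')$ induces an isomorphism $H\simeq H'$ which carries $\chi$ to $\chi'$. The automorphisms of $H$ induce at most $b!$ permutations of $Y(H)$. It follows that
\[
g(n)\ge\frac1{b!}\sum_He_H^t.
\]
Therefore $g_k(n)\le b!\,(1-1/b)^tg(n)\le\varepsilon g(n)$.
\end{proof}

\end{document}
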